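\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GL}{\mathrm{GL}}

\title[Degrees of Self-Maps of Simply Connected Manifolds]{Integers Occurring as Degrees of Self-Maps of\\ Simply Connected Manifolds}
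\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Duan and Wang (2003) described the degrees of self-maps of a simply connected $4$-manifold in terms of its intersection form. For $\CP^2\#\CP^2$ they are the sums of two squares. We count the degrees for every closed simply connected manifold. Either no degree other than $0,\pm1$ occurs, or the number of degrees in $[1,x]$ is $\sim cx^{1/k}\log^{\delta-1}x$. Here the integer $k\ge1$ and the rational number $\delta\in(0,1]$ are explicit invariants of the rational homotopy type, and every such pair $(k,\delta)$ occurs. The proof has three parts:
\begin{enumerate}
\item We control the power to which a large prime can divide a degree by means of cocharacters of an algebraic group.
\item We factor maps through the genus of the manifold, which encodes the remaining obstruction in a finite commutative monoid.
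\item We show that multiplicative functions with values in such a monoid have a limiting distribution on the squarefree integers built from a Frobenian set of primes.
\end{enumerate}
The same law holds for the indices with which a finitely generated torsion-free nilpotent group embeds in itself.
\end{abstract}

\maketitle

\section{Introduction}

For closed oriented manifolds $M$ and $N$ of the same dimension, the \emph{mapping degree set} $D(M,N)\subseteq\Z$ consists of the degrees of the continuous maps $M\to N$. We abbreviate $D(N,N)$ to $D(N)$. The problem of determining these sets goes back to Hopf, and the answer is often arithmetic. For example,
\[
D(S^n)=\Z,\qquad D(\CP^n)=\{a^n\colon a\in\Z\},\qquad D(\CP^2\#\CP^2)=\{a^2+b^2\colon a,b\in\Z\}.
\]
The set $D(N)$ has been described for $3$-manifolds~\cite{swwz} and for various highly connected manifolds~\cite{duan-wang}. For general simply connected manifolds, attention has centered on whether it is infinite. This is so when $N$ is formal~\cite{sullivan}, or more generally has positive weights~\cite{bmss}, but there are many \emph{inflexible} examples with $D(N)\subseteq\{0,\pm1\}$~\cite{arkowitz-lupton,crowley-loh,amann}.

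In the other direction, Neofytidis, Wang and Wang~\cite{nww} posed the realization problem: which sets of integers are mapping degree sets? Costoya, Mu\~noz and Viruel~\cite{cmv} showed that all finite sets containing $0$ are. Infinite sets are less well understood. It is known that not every multiplicatively closed set containing $0$ and $1$ has the form $D(N)$~\cite{nstww}. We consider the counting version of both problems.

\begin{question}
How many integers up to $x$ are degrees of self-maps of a given closed simply connected manifold, and which rates of growth are possible?
\end{question}

Write $D(M,N;x)$ for the number of elements of $D(M,N)$ in $[1,x]$, and set $D(N;x):=D(N,N;x)$. In dimension four, the question becomes one about quadratic forms.

\begin{theorem}[Duan and Wang~\cite{duan-wang}]\label{thm:dw}
Let $N$ be a closed oriented simply connected $4$-manifold with intersection matrix $J$. Then $d\in D(N)$ if and only if $B^{\top}JB=dJ$ for some integer matrix $B$.
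\end{theorem}

Together with Landau's theorem on sums of two squares, this gives $D(\CP^2\#\CP^2;x)\sim cx\log^{-1/2}x$. In higher dimensions the cohomology ring no longer determines the degrees, and unstable homotopy groups of spheres enter. To our knowledge, not even the order of magnitude of $D(N;x)$ was known in general.

\subsection{Main results}

Let $N$ be a closed oriented simply connected manifold of dimension $n\geq 2$. The self-equivalences of its rationalization act on $H_*(N;\Q)$. Let $\bG\subseteq\GL(H_*(N;\Q))$ be the identity component of the Zariski closure of their image.

We call a cocharacter $\lambda\colon\mathbb{G}_m\to\bG_{\Qbar}$ \emph{nonnegative} if all of its weights on homology are nonnegative. Its \emph{height} is its weight on $H_n$. For $j\ge1$, let $\Lambda_j$ be the set of conjugacy classes of nonnegative cocharacters of height $j$. This is a finite set (Lemma~\ref{lem:finite}) on which $\mathrm{Gal}(\Qbar/\Q)$ acts. If some $\Lambda_j$ is nonempty, we define
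\begin{equation}\label{eq:invariants}
\begin{aligned}
k&:=\min\{j\ge1\colon\Lambda_j\ne\emptyset\},\\
\delta&:=\text{the proportion of elements of $\mathrm{Gal}(\Qbar/\Q)$ with a fixed point on $\Lambda_k$.}
\end{aligned}
\end{equation}
Thus $\delta$ is a rational number in $(0,1]$.

\begin{maintheorem}\label{thm:main}
If every $\Lambda_j$ is empty, then $D(N)\subseteq\{0,\pm1\}$. Otherwise there is a constant $c>0$ such that
\[
D(N;x)\sim c\,x^{1/k}\log^{\delta-1}x.
\]
In the second case, the same asymptotic holds for $D(M,N;x)$, with a constant $c>0$ depending on $M$ and $N$, whenever $M$ is a closed oriented simply connected $n$-manifold which has the same Betti numbers as $N$ and admits a map of positive degree to $N$.
\end{maintheorem}

Negative degrees are counted by reversing the orientation of $M$. For $N=\CP^2\#\CP^2$, the group $\bG$ is the torus whose rational points are $\Q(i)^\times$. The set $\Lambda_1$ has two elements, which complex conjugation exchanges, so $(k,\delta)=(1,\frac12)$ and we recover Landau's exponent.

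Unlike $k$ and $\delta$, the constant $c$ is not a rational homotopy invariant. By Theorem~\ref{thm:dw}, it equals $1$ for $S^2\times S^2$ and $\frac34$ for the rationally equivalent manifold $\CP^2\#\overline{\CP}{}^2$.

Our second theorem shows that the list of growth rates in Theorem~\ref{thm:main} cannot be shortened. The two theorems together answer the question above.

\begin{maintheorem}\label{thm:realize}
For every integer $k\ge1$ and every rational $\delta\in(0,1]$, there is a smooth closed simply connected manifold $N$ with $D(N;x)\sim cx^{1/k}\log^{\delta-1}x$ for some $c>0$.
\end{maintheorem}

To pass from the order of magnitude to an asymptotic, we use the following distribution result. Its analogue for all positive integers belongs to the theory of semigroup-valued multiplicative functions developed by Ruzsa~\cite{ruzsa}. Frobenian sets are recalled in Section~\ref{subsec:analytic}.

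\begin{maintheorem}\label{thm:monoid}
Let $P$ be a Frobenian set of primes of positive density, and let $\cN_P$ be the set of squarefree positive integers whose prime factors lie in $P$. Let $\rho$ be any function from $P$ to a finite commutative monoid $\cM$, and put $\rho(m):=\prod_{p\mid m}\rho(p)$. Then, for every $\mu\in\cM$, the proportion of $m\in\cN_P\cap[1,x]$ with $\rho(m)=\mu$ converges as $x\to\infty$.
\end{maintheorem}

Call a positive integer $d$ \emph{locally admissible} for $N$ if, for every prime $p$, the localization $N_{(p)}$ has a self-map whose degree has the same $p$-adic valuation as $d$.

\begin{maincorollary}\label{cor:consequences}
Let $N$ be a closed simply connected manifold with $D(N)$ infinite.
\begin{enumerate}[(i)]
\item $D(N)$ has a natural density, which is positive if and only if $k=\delta=1$.
\item The nonzero elements of $D(N)$ do not lie in a finitely generated subgroup of $\Q^\times$. In particular, $D(N)$ is not the union of $\{0\}$ and a geometric progression.
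\item The degrees have positive lower density among the locally admissible integers.
\end{enumerate}
\end{maincorollary}

The argument also applies to nilmanifolds, where it takes the following group-theoretic form.

\begin{maintheorem}\label{thm:nilpotent}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group which is isomorphic to a proper subgroup of itself. The number of integers up to $x$ that occur as the index of a subgroup isomorphic to $\Gamma$ is $\sim cx^{1/k}\log^{\delta-1}x$, for some $c>0$, some integer $k\ge1$ and some rational $\delta\in(0,1]$.
\end{maintheorem}

\subsection{Techniques and outline of the proofs}

Whether $d$ is a degree is decided by conditions of three kinds:
\begin{enumerate}[(a)]
\item conditions at the large primes dividing $d$;\label{it:a}
\item conditions at finitely many small primes, where torsion in homotopy groups intervenes;\label{it:b}
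\item a global condition, since local self-maps need not glue to a self-map of $N$.\label{it:c}
\end{enumerate}
Only~\ref{it:a} has to be computed. At a large prime, self-maps are endomorphisms of a fixed differential graded Lie algebra, by a theorem of Anick. The Cartan decomposition then shows that every degree has the form $sm^k$. Here $m\in\cN_P$ for a Frobenian set $P$ of density $\delta$, and $s$ lies in a set much sparser than the $k$th powers. The Cartan decomposition plays a similar role in the study of local zeta functions of nilpotent groups~\cite{ds-lubotzky}.

Next, we fix $s$ and ask which $m$ occur. Gluing local self-maps produces a map $Y\to N$ whose source lies in the \emph{genus} of $N$, and the genus is finite by a theorem of Wilkerson. It serves as a substitute for the class group in Odoni's count of norms of algebraic integers~\cite{odoni}. It is not a group, so we work with the relations ``there is a map $Y\to Z$ of degree $d$'' on the genus. These are multiplicative in coprime values of $d$. Hence~\ref{it:b} and~\ref{it:c} depend only on the image of $m$ in a finite commutative monoid. We know nothing about how this image varies over primes, and this is why $\rho$ is arbitrary in Theorem~\ref{thm:monoid}.

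We then sum over $s$. For this we use the summation argument of Matschke and Mudigonda~\cite[Section~4]{matschke-mudigonda}, in which a polynomially sparse parameter is cut off at a power of $\log x$ and its tail is bounded trivially.

These steps give an asymptotic with a constant $c\ge0$. To show that $c>0$, we construct maps of nonzero degree from $N$ to the spaces $Y$ above, using a central cocharacter.

\subsection{Future work}

Our results determine the possible growth rates of $D(N)$, but they do not classify the sets themselves. They also express $c$ only as a convergent sum of densities, and give no error term. If the relations on the genus attached to $p^k$ depend only on a Frobenius class of $p$, then the Selberg--Delange method should supply one. It would also be natural to treat finite fundamental groups, and nilpotent spaces in general.

\subsection{Organization}

Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:local} treats large primes, and Section~\ref{sec:order} finds the order of magnitude of $D(M,N;x)$. Theorem~\ref{thm:monoid} is proved in Section~\ref{sec:monoid}. In Section~\ref{sec:constant} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:consequences}. Sections~\ref{sec:realize} and~\ref{sec:nilpotent} contain the proofs of Theorems~\ref{thm:realize} and~\ref{thm:nilpotent}.

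\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The letter $p$ is reserved for primes, and $v_p$ is the $p$-adic valuation. Implied constants may depend on $M$ and $N$.

A \emph{finite complex} is a space homotopy equivalent to a finite CW complex. For a simply connected space $X$ and a set $Q$ of primes, we write $X_{(Q)}$ for its localization at $Q$, $X[1/Q]$ for its localization away from $Q$, and $X_0$ for its rationalization. The corresponding subrings of $\Q$ are $\Z_{(Q)}$ and $\Z[1/Q]$. An integer in place of $Q$ stands for the set of its prime factors.

Degrees and the sets $D(X,Y)$ make sense for oriented Poincar\'e complexes of the same dimension. By Poincar\'e duality, a map of nonzero degree is injective on rational cohomology. If its source and target are simply connected and have the same Betti numbers, it is therefore a rational equivalence, and it induces an equivalence of $p$-localizations for all but finitely many $p$.

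\subsection{Mean values of multiplicative functions}\label{subsec:analytic}

A set $P$ of primes is \emph{Frobenian} if, up to finitely many primes, membership in $P$ is determined by the Frobenius class in a fixed finite Galois extension of $\Q$. Put $\cN_P(x):=\#(\cN_P\cap[1,x])$. If $P$ is Frobenian of density $\delta>0$, then the Selberg--Delange method gives~\cite[\S2]{serre}
\begin{equation}\label{eq:sd}
\cN_P(x)\sim c_P\,x\log^{\delta-1}x\qquad\text{with }c_P>0.
\end{equation}
We also need a special case of the comparison theorem of Indlekofer, K\'atai and Wagner, which extends theorems of Wirsing and Hal\'asz.

\begin{theorem}[\cite{ikw}]\label{thm:ikw}
Let $P$ be Frobenian of positive density. Let $g$ be a multiplicative function supported on $\cN_P$ with $|g|\le1$, and put $\bar g(x):=\cN_P(x)^{-1}\sum_{m\le x}g(m)$.
\begin{enumerate}[(i)]
\item If $\sum_{p\in P}|1-g(p)|/p<\infty$, then $\bar g(x)$ converges.
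\item If $\sum_{p\in P}\big(1-\operatorname{Re}g(p)p^{-i\tau}\big)/p=\infty$ for every real $\tau$, then $\bar g(x)\to0$.
\end{enumerate}
\end{theorem}

\subsection{Localization and the genus}

We use two standard facts~\cite[Chapter~II]{hmr}. In both, $Q$ is any set of primes.
\begin{enumerate}[(L1)]
\item\label{it:fracture} A simply connected finite complex $X$ is the homotopy pullback of $X_{(Q)}\to X_0\leftarrow X[1/Q]$. Hence maps to $X_{(Q)}$ and $X[1/Q]$ that become homotopic in $X_0$ come from a map to $X$.
\item\label{it:mixing} (Zabrodsky mixing.) Let $X$ and $Z$ be simply connected finite complexes, and let $\theta\colon X_0\to Z_0$ be an equivalence. The homotopy pullback $Y$ of
\[
X_{(Q)}\longrightarrow X_0\xrightarrow{\ \theta\ }Z_0\longleftarrow Z[1/Q]
\]
is simply connected, and the projections identify $Y_{(Q)}$ with $X_{(Q)}$ and $Y[1/Q]$ with $Z[1/Q]$.
\end{enumerate}
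The space $Y$ in~\ref{it:mixing} is a finite complex, because its total homology is finitely generated after each of the two localizations.

The \emph{genus} of $N$ is the set of homotopy types of simply connected finite complexes $Y$ with $Y_{(p)}\simeq N_{(p)}$ for all $p$.

\begin{theorem}[Wilkerson~\cite{wilkerson}]\label{thm:wilkerson}
The genus of a simply connected finite complex is finite.
\end{theorem}

If $Y$ is in the genus of $N$, then $H_n(Y;\Z)\cong\Z$. Cap product with a generator is an isomorphism after localizing at any prime, so $Y$ is a Poincar\'e complex. Let $\cC$ be the finite set of \emph{oriented} homotopy types in the genus of $N$.

\subsection{Lie models away from small primes}

Anick extended Quillen's Lie models to subrings of $\Q$ in which all primes below a bound, depending only on the dimension, are inverted. His models are built from the chains on the loop space, and so they commute with extension of scalars. Applied to a cell structure that is minimal away from the torsion primes of $N$, his equivalence of homotopy categories gives the following.

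\begin{theorem}[Anick~\cite{anick-hopf,anick-local}]\label{thm:anick}
There are a finite set $S_0$ of primes and a differential graded Lie algebra $(L,\partial)$ over $R=\Z[1/S_0]$ with the following properties.
\begin{enumerate}[(i)]
\item As a graded Lie algebra, $L$ is free on the free $R$-module $\bigoplus_{i\ge1}H_{i+1}(N;R)$, with $H_{i+1}$ in degree $i$. Moreover $\partial L\subseteq[L,L]$.
\item For every ring $R\subseteq R'\subseteq\Q$, homotopy classes of self-maps of the $R'$-localization of $N$ correspond to homotopy classes of endomorphisms of $L\otimes R'$. The correspondence respects composition and enlargement of $R'$, and it identifies the action on reduced homology with the action on $(L/[L,L])\otimes R'$.
\item $L\otimes\Q$ is the Quillen model of $N$, so that $H_i(L\otimes\Q)\cong\pi_{i+1}(N)\otimes\Q$ naturally.
\end{enumerate}
\end{theorem}

\subsection{Reductive groups}

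Let $\bH\subseteq\GL_r$ be a connected reductive group over $\Q$. Away from a finite set of primes it extends to a reductive closed subgroup scheme of $\GL_r$, and the following statements hold.
\begin{enumerate}[(R1)]
\item\label{it:cartan} (Cartan decomposition~\cite[\S3]{tits}.) Every element of $\bH(\Q_p)$ lies in $\bH(\Z_p)\lambda(p)\bH(\Z_p)$ for some cocharacter $\lambda$ defined over $\Z_p$.
\item\label{it:rational} A geometric conjugacy class of cocharacters has a representative over $\Z_p$ if and only if it is fixed by Frobenius at $p$. Indeed, $\bH$ is quasi-split over $\Z_p$, and one takes the dominant representative. Here we fix an embedding $\Qbar\hookrightarrow\Qbar_p$.
\item\label{it:wa} (Weak approximation~\cite[Theorem~7.7]{pr}.) For every finite set $Q$ of the remaining primes, $\bH(\Q)$ is dense in $\prod_{p\in Q}\bH(\Q_p)$.
\end{enumerate}

\section{Degrees at Large Primes}\label{sec:local}

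Put $W:=L_{\le n}\otimes\Q$ and $V:=(L/[L,L])\otimes\Q$. Both are finite-dimensional, and $V$ is the reduced rational homology of $N$. The automorphisms of $(L\otimes\Q,\partial)$ form an algebraic group $\bA\subseteq\GL(W)$. Its action on $H_n$ is a character $\deg\colon\bA\to\mathbb{G}_m$.

An endomorphism of $L\otimes\Q$ which is invertible on $V$ is an automorphism. Hence every self-map of nonzero degree in Theorem~\ref{thm:anick} is represented by an element of $\bA(\Q)$. For $p\notin S_0$, we call an element of $\bA(\Q_p)$ \emph{$p$-integral} if it maps $L_{\le n}\otimes\Z_p$ into itself.

The kernel of $\bA\to\GL(V)$ is unipotent, since it acts trivially on the graded pieces of the filtration by bracket length. The rational points of the identity component $\bA^0$ are Zariski dense in it, so its image is $\bG$. Fix a Levi decomposition $\bA^0=\bU\rtimes\bH$ and a maximal torus $\bT\subseteq\bH$, both over $\Q$. Then $\bH$ maps isomorphically onto a Levi subgroup of $\bG$, and we may regard $\Lambda_j$ as a set of conjugacy classes of cocharacters of $\bH$. The weights of a cocharacter on $W$ are sums of its weights on $V$. Thus a nonnegative cocharacter also has nonnegative weights on $W$.

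\begin{lemma}\label{lem:finite}
The torus $\bT$ has finitely many nonnegative cocharacters of each height, so each $\Lambda_j$ is finite. If every $\Lambda_j$ is empty, then $D(N)\subseteq\{0,\pm1\}$.
\end{lemma}

\begin{proof}
The group $\bG$ preserves cup products. By Poincar\'e duality, the weights on $H_*(N;\Q)$ of a cocharacter of height $j$ are symmetric under $w\mapsto j-w$. If they are nonnegative, they lie in $[0,j]$. As $\bT$ acts faithfully on homology, the first claim follows.

Suppose that $N$ has a self-map of degree $d$ with $|d|>1$. Some iterate acts on homology by an element $g\in\bG(\Q)$. The semisimple part $g_s$ of $g$ lies in a maximal torus $\bT'$ of $\bG_{\Qbar}$. Choose a valuation $v$ on $\Qbar$ above a prime dividing $d$. Then $\chi\mapsto v(\chi(g_s))$ is a homomorphism from the character group of $\bT'$ to $\Q$, and a positive multiple of it is a cocharacter. This cocharacter is nonnegative because the eigenvalues of $g$ are algebraic integers. Its height is positive because $v(d)>0$.
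\end{proof}

From here until the end of Section~\ref{sec:constant}, we assume that some $\Lambda_j$ is nonempty, define $k$ and $\delta$ by~\eqref{eq:invariants}, and fix $M$ as in Theorem~\ref{thm:main}.

Let $z$ be the sum of all nonnegative cocharacters of $\bT$ of height $k$. The set being summed is stable under the Galois group and the Weyl group. Hence $z$ is defined over $\Q$ and is central in $\bH$. It is nonnegative, and
\begin{equation}\label{eq:dominates}
z-\lambda\text{ is nonnegative for every nonnegative cocharacter $\lambda$ of $\bH$ of height $k$.}
\end{equation}
This is clear for cocharacters of $\bT$, and it follows in general by conjugation.

Fix an $\bA^0$-stable filtration of $V$ on whose graded pieces $\bU$ acts trivially. Since $\bH$ is reductive, there is an $\bH$-equivariant isomorphism $V\cong\operatorname{gr}V$. We now choose a finite set $S\supseteq S_0$ of primes such that, away from $S$:
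\begin{enumerate}[(S1)]
\item statements \ref{it:cartan}--\ref{it:wa} hold, and the splitting field of $\bT$ is unramified;
\item\label{it:reps} fixed representatives of the finitely many cosets in $\bA(\Q)/\bA^0(\Q)$ are integral, as are their inverses;
\item\label{it:gr} the isomorphism $V\cong\operatorname{gr}V$ identifies the lattices induced by $L$;
\item\label{it:z} the lattice $L_{\le n}$ is the direct sum of its weight spaces under $z$;
\item\label{it:M} $M_{(p)}\simeq N_{(p)}$.
\end{enumerate}
Let $P$ be the set of $p\notin S$ whose Frobenius has a fixed point on $\Lambda_k$. It is Frobenian of density $\delta$.

\begin{proposition}\label{prop:local}
Let $p\notin S$.
\begin{enumerate}[(i)]
\item If $N_{(p)}$ has a self-map of nonzero degree $d$, then either $v_p(d)=0$, or $v_p(d)>k$, or $v_p(d)=k$ and $p\in P$.
\item If $p\in P$, there is an element $h_p\in\bH(\Q_p)$ with $v_p(\deg h_p)=k$ such that both $h_p$ and $h_p^{-1}z(p)$ are $p$-integral.
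\end{enumerate}
\end{proposition}

\begin{proof}
For (i), suppose that $j:=v_p(d)\ge1$. The map is represented by a $p$-integral element $g\in\bA(\Q)$. By~\ref{it:reps}, we may assume that $g\in\bA^0(\Q)$ without changing $v_p(\deg g)$. Write $g=uh$ with $u\in\bU(\Q)$ and $h\in\bH(\Q)$. Then $\deg h=\deg g$, and $g$ and $h$ act identically on $\operatorname{gr}V$. By~\ref{it:gr}, $h$ maps the $p$-adic lattice in $V$ into itself.

By~\ref{it:cartan}, we have $h\in\bH(\Z_p)\lambda(p)\bH(\Z_p)$ with $\lambda$ defined over $\Z_p$. Then $\lambda(p)$ also maps this lattice into itself, so $\lambda$ is nonnegative. Its height is $v_p(\deg h)=j$. Thus $\Lambda_j$ has a point fixed by Frobenius at $p$, which proves (i).

For (ii), statement~\ref{it:rational} gives a nonnegative cocharacter $\lambda$ of height $k$ over $\Z_p$. Take $h_p:=\lambda(p)$. By~\ref{it:z}, the lattice $L_{\le n}\otimes\Z_p$ is the direct sum of its joint weight spaces under the commuting cocharacters $\lambda$ and $z$. On each of them, $h_p$ and $h_p^{-1}z(p)$ act by nonnegative powers of $p$, by~\eqref{eq:dominates}.
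\end{proof}

\section{The Asymptotics of $D(M,N;x)$ up to Constants}\label{sec:order}

Write $\Phi(x):=x^{1/k}\log^{\delta-1}x$. This section establishes the correct order of growth.

\begin{theorem}\label{thm:order}
We have $D(M,N;x)\asymp\Phi(x)$ for large $x$.
\end{theorem}

\subsection{The upper bound}

Let $\Sigma$ be the set of positive integers $s$ such that $v_p(s)=0$ or $v_p(s)>k$ for every $p\notin S$. Let
\[
E^*:=\{sm^k\colon s\in\Sigma,\ m\in\cN_P,\ \gcd(s,m)=1\}.
\]
Each element of $E^*$ determines its pair $(s,m)$. By Proposition~\ref{prop:local}(i) and~\ref{it:M}, the set $E^*$ contains all positive elements of $D(M,N)$. It also contains all integers that are locally admissible for $N$.

For $E\subseteq E^*$, let $E(x)$ be the number of elements of $E$ up to $x$, and let $E_s(x)$ be the number of those with a given value of $s$.

\begin{lemma}\label{lem:sum}
For every $E\subseteq E^*$ we have $E(x)\ll\Phi(x)$. If $E_s(x)/\Phi(x)$ tends to a limit $c_s$ for each $s\in\Sigma$, then $E(x)/\Phi(x)$ tends to $\sum_{s\in\Sigma}c_s<\infty$.
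\end{lemma}

\begin{proof}
Choose $\eta>0$ with $\frac1k-\eta>\frac1{k+1}$. The Euler product for $\sum_{s\in\Sigma}s^{\eta-1/k}$ converges. Put $y:=\log^{1/\eta}x$. The trivial bound $E_s(x)\le(x/s)^{1/k}$ gives
\[
\sum_{s\in\Sigma,\ s>y}E_s(x)\ll x^{1/k}y^{-\eta}=\frac{x^{1/k}}{\log x}=o(\Phi(x)),
\]
because $\delta>0$. For $s\le y$ and large $x$, estimate~\eqref{eq:sd} gives
\[
E_s(x)\le\cN_P\big((x/s)^{1/k}\big)\ll s^{-1/k}\Phi(x)
\]
uniformly in $s$. Since $\sum_{s\in\Sigma}s^{-1/k}$ converges, the first claim follows. The second follows by dominated convergence.
\end{proof}

\subsection{The lower bound}

We need a way to produce self-maps at the primes of $S$. The following lemma uses induction up the Postnikov tower, as in Sullivan's proof that groups of self-equivalences are arithmetic~\cite[\S10]{sullivan}.

\begin{lemma}\label{lem:power}
Let $g$ be a self-equivalence of $N_0$ which acts diagonalizably on each $\pi_i(N)\otimes\Q$, with eigenvalues in $\Z_{(S)}^\times$. Then some positive power of $g$ is the rationalization of a self-map of $N_{(S)}$.
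\end{lemma}

\begin{proof}
Let $X_i$ be the $i$th Postnikov section of $N_{(S)}$, and let $g_i$ be the map induced by $g$ on $(X_i)_0$. For large $i$, homotopy classes of self-maps of $N_{(S)}$ and of $X_i$ agree, and the same holds rationally. It is therefore enough to show by induction on $i$ that a power of $g_i$ comes from a self-equivalence of $X_i$. The case $i=1$ is trivial. We replace $g$, and the maps realizing it, by powers whenever convenient.

Suppose that $g_{i-1}$ comes from a self-equivalence $f'$ of $X_{i-1}$. The map $X_i\to X_{i-1}$ is a principal fibration with fiber $K(\pi,i)$, where $\pi$ is a finitely generated $\Z_{(S)}$-module. It is classified by some $\kappa\in H^{i+1}(X_{i-1};\pi)$.

By hypothesis, $g$ stabilizes a $\Z_{(S)}$-lattice $B_0$ in $\pi\otimes\Q$. The lattice $\pi/\text{torsion}$ lies between $aB_0$ and $a^{-1}B_0$ for some positive integer $a$, and there are finitely many such lattices. After passing to a power, the action of $g$ on $\pi\otimes\Q$ therefore comes from an automorphism $\alpha$ of $\pi$.

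The automorphism $\alpha_*^{-1}f'^*$ of $H^{i+1}(X_{i-1};\pi)$ fixes $\kappa$ rationally, since $g_{i-1}$ lifts to $g_i$. It thus permutes the finite set $\kappa+\text{torsion}$, and after passing to a power it fixes $\kappa$. We obtain a self-equivalence $f$ of $X_i$ which covers $f'$ and intertwines the action of $K(\pi,i)$ through $\alpha$.

For $u\in H^i(X_{i-1};\pi\otimes\Q)$, let $\tau_u$ be the self-equivalence of $(X_i)_0$ given by translating the fibers by $u$. The map $g_if_0^{-1}$ covers the identity, so it is translation by a class in $H^i(X_i;\pi\otimes\Q)$. This class vanishes on the fiber, because $g_if_0^{-1}$ acts trivially on $\pi\otimes\Q$. By the Serre exact sequence it comes from the base. Hence $g_i=\tau_uf_0$ for some $u$.

We have $\tau_v\tau_{v'}=\tau_{v+v'}$ and $f_0\tau_vf_0^{-1}=\tau_{\beta v}$, where $\beta:=\alpha_*(f'^*)^{-1}$. It follows that
\begin{equation}\label{eq:power}
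g_i^e=\tau_{u+\beta u+\dots+\beta^{e-1}u}\,f_0^e\qquad(e\ge1).
\end{equation}
The image $B$ of $H^i(X_{i-1};\pi)$ in $H^i(X_{i-1};\pi\otimes\Q)$ is a lattice with $\beta B=B$. Choose a positive integer $b$ with $u\in b^{-1}B$. The map $v\mapsto u+\beta v$ permutes the finite set $b^{-1}B/B$. If $e$ is its order, then the class in~\eqref{eq:power} lies in $B$. Hence $g_i^e$ comes from a self-equivalence of $X_i$.
\end{proof}

\begin{proposition}\label{prop:return}
For every $m\in\cN_P$ there is a $Y\in\cC$ which admits a map $Y\to N$ of degree $m^k$ and a map $N\to Y$ of positive degree.
\end{proposition}

\begin{proof}
We may assume that $m>1$. The element $z(m)$ acts diagonalizably on the rational homotopy groups, by Theorem~\ref{thm:anick}(iii). Its eigenvalues are powers of $m$, and $m$ is a unit in $\Z_{(S)}$. By Lemma~\ref{lem:power}, there is a $t\ge1$ such that $z(m)^t$ comes from a self-map of $N_{(S)}$. By~\ref{it:z} and Theorem~\ref{thm:anick}, it also comes from a self-map of $N[1/S]$. Thus~\ref{it:fracture} gives a map $F\colon N\to N$ whose rationalization is $z(m)^t$. Its degree is a power of $m$, and in particular is positive.

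With $h_p$ as in Proposition~\ref{prop:local}(ii), use~\ref{it:wa} to choose $\varphi\in\bH(\Q)$ such that $\varphi\in h_p\bH(\Z_p)$ for all $p\mid m$. Put $\psi:=\varphi^{-1}z(m)^t$. For $p\mid m$, the element $\varphi$ is $p$-integral and $v_p(\deg\varphi)=k$. Moreover
\[
\psi\in\bH(\Z_p)\cdot h_p^{-1}z(p)\cdot z(m^t/p),
\]
so $\psi$ is $p$-integral too. By Theorem~\ref{thm:anick}, both $\varphi$ and $\psi$ define self-maps of $N_{(m)}$.

Let $Y$ be the homotopy pullback of
\[
N_{(m)}\longrightarrow N_0\xrightarrow{\ \varphi\ }N_0\longleftarrow N[1/m].
\]
By~\ref{it:mixing}, it lies in the genus of $N$. The maps $Y\to N_{(m)}\xrightarrow{\varphi}N_{(m)}$ and $Y\to N[1/m]$ agree in $N_0$, so they come from a map $Y\to N$. Its degree has valuation $k$ at the primes dividing $m$, and valuation $0$ at all others. We orient $Y$ so that this degree is $m^k$.

Finally, the maps $N\to N_{(m)}\xrightarrow{\psi}N_{(m)}$ and $N\xrightarrow{F}N\to N[1/m]$ define a map $N\to Y$, because $\varphi\psi=z(m)^t$. The composite $N\to Y\to N$ is rationally $z(m)^t$. Hence $N\to Y$ has positive degree.
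\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The upper bound is Lemma~\ref{lem:sum}. For each $Y\in\cC$ that receives a map of positive degree from $M$, fix one such degree $s_Y$. Let $s^*$ be the largest of these finitely many integers.

Since $M$ maps to $N$ with positive degree, Proposition~\ref{prop:return} shows that for every $m\in\cN_P$ we have $s_Ym^k\in D(M,N)$ for some such $Y$. A given integer arises in this way from at most $\#\cC$ values of $m$. Therefore~\eqref{eq:sd} gives
\[
D(M,N;x)\ge\frac{1}{\#\cC}\,\cN_P\big((x/s^*)^{1/k}\big)\gg\Phi(x).\qedhere
\]
\end{proof}

\section{Functions with Values in a Finite Monoid: Proving Theorem~\ref{thm:monoid}}\label{sec:monoid}

In this section, $P$ is an arbitrary Frobenian set of positive density.

\begin{proof}[Proof of Theorem~\ref{thm:monoid}]
For $r\in\cM$, let $P_r:=\{p\in P\colon\rho(p)=r\}$, and let $\omega_r(m)$ be the number of prime factors of $m$ in $P_r$. Then $\rho(m)=\prod_rr^{\omega_r(m)}$. Call $r$ \emph{heavy} if $\sum_{p\in P_r}1/p$ diverges, and \emph{light} otherwise.

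Choose $t\ge1$ with $r^{2t}=r^t$ for all $r\in\cM$. The functions on $\Z_{\ge0}$ that have period $t$ from $t$ onwards are spanned by the exponentials $j\mapsto\zeta^j$ with $\zeta^t=1$, together with the indicator functions of the points $0,\dots,t-1$. Hence the indicator function of the condition $\rho(m)=\mu$ is a finite linear combination of products
\begin{equation}\label{eq:product}
\prod_{r\in\cM}e_r(\omega_r(m)),
\end{equation}
where each $e_r$ is one of these exponentials or point indicators. We show that the mean of~\eqref{eq:product} over $\cN_P\cap[1,x]$ converges.

First suppose that $e_r$ is a point indicator for some heavy $r$. Then~\eqref{eq:product} has absolute value at most $2^t\cdot2^{-\omega_r(m)}$. Theorem~\ref{thm:ikw}(ii) applies to $g(m)=2^{-\omega_r(m)}$, so the mean tends to zero.

Otherwise, point indicators occur only for light $r$. Write each of them as an integral over the unit circle, using $\mathbf{1}_{j=j_0}=\int_0^1e^{2\pi i\theta(j-j_0)}\,d\theta$. By dominated convergence, it is enough to treat
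\[
g(m)=\prod_{r\in\cM}\zeta_r^{\omega_r(m)},
\]
where $|\zeta_r|=1$ for all $r$ and $\zeta_r^t=1$ for heavy $r$. If $\zeta_r=1$ for every heavy $r$, then Theorem~\ref{thm:ikw}(i) applies.

If $\zeta_r\ne1$ for some heavy $r$, we verify the hypothesis of Theorem~\ref{thm:ikw}(ii). For $\tau=0$, the primes of $P_r$ already make the series diverge. Suppose that it converges for some $\tau\ne0$. We have $1-\operatorname{Re}w^t\le t^2(1-\operatorname{Re}w)$ for $|w|=1$, and $g(p)^t=1$ outside a set of primes with convergent reciprocal sum. It follows that
\[
\sum_{p\in P}\frac{1-\cos(t\tau\log p)}{p}<\infty.
\]
However, the cosine is nonpositive when $\log p$ lies in one of a sequence of equally spaced intervals of fixed length. By Chebotarev's theorem, the $j$th interval contributes $\gg1/j$ to the sum for large $j$. This is a contradiction, so the mean of $g$ tends to zero.
\end{proof}

\section{The Leading Constant: Proving Theorem~\ref{thm:main} and Corollary~\ref{cor:consequences}}\label{sec:constant}

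We return to the set $P$ of Section~\ref{sec:local}. The monoid to which we apply Theorem~\ref{thm:monoid} comes from the following factorization of maps.

\begin{lemma}\label{lem:factor}
Let $a$ and $b$ be coprime positive integers, and let $Z\in\cC$. Suppose either that $X\in\cC$, or that $X=M$ and $b$ has no prime factor in $S$. Then $ab\in D(X,Z)$ if and only if there is a $Y\in\cC$ with $a\in D(X,Y)$ and $b\in D(Y,Z)$.
\end{lemma}

\begin{proof}
One direction follows by composing maps. For the other, let $f\colon X\to Z$ have degree $ab$. It is a rational equivalence. Let $Y$ be the homotopy pullback of
\[
X_{(b)}\longrightarrow X_0\xrightarrow{\ f_0\ }Z_0\longleftarrow Z[1/b].
\]
By~\ref{it:mixing}, we have $Y_{(p)}\simeq X_{(p)}$ for $p\mid b$, and $Y_{(p)}\simeq Z_{(p)}$ for $p\nmid b$. In both cases this is $N_{(p)}$, by~\ref{it:M} when $X=M$. So $Y$ lies in the genus of $N$.

The maps $X\to X_{(b)}$ and $X\xrightarrow{f}Z\to Z[1/b]$ define a map $u\colon X\to Y$, which is an equivalence at the primes dividing $b$. By~\ref{it:fracture}, the maps $Y\to X_{(b)}\xrightarrow{f}Z_{(b)}$ and $Y\to Z[1/b]$ define a map $v\colon Y\to Z$, which is an equivalence at all other primes.

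The composite $vu$ agrees with $f$ rationally, so $\deg u\cdot\deg v=ab$. Here $\deg u$ is coprime to $b$, while every prime factor of $\deg v$ divides $b$. Hence $\deg v=\pm b$. For one of the two orientations of $Y$, we have $\deg v=b$ and $\deg u=a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is part of Lemma~\ref{lem:finite}. For the others, define for each $d\ge1$ a relation on $\cC$ by
\[
\mathcal{R}(d):=\{(Z,Y)\in\cC\times\cC\colon d\in D(Y,Z)\}.
\]
The relations on $\cC$ form a monoid under composition, and this monoid is finite by Theorem~\ref{thm:wilkerson}. Lemma~\ref{lem:factor} shows that
\[
\mathcal{R}(a)\mathcal{R}(b)=\mathcal{R}(ab)=\mathcal{R}(b)\mathcal{R}(a)\qquad\text{whenever }\gcd(a,b)=1.
\]
Thus the elements $\rho(p):=\mathcal{R}(p^k)$, for $p\in P$, generate a finite commutative monoid $\cM$. Moreover $\mathcal{R}(m^k)=\rho(m)$ for all $m\in\cN_P$ with $m>1$.

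Let $E$ be the set of positive elements of $D(M,N)$. Fix $s\in\Sigma$, and let $P(s)$ be the Frobenian set obtained from $P$ by deleting the primes dividing $s$. For $m\in\cN_{P(s)}$ with $m>1$, Lemma~\ref{lem:factor} gives
\[
sm^k\in E\iff\text{there is a $Y\in\cC$ with $s\in D(M,Y)$ and $(N,Y)\in\rho(m)$.}
\]
The condition on the right depends on $m$ only through $\rho(m)$. By Theorem~\ref{thm:monoid}, it holds for a limiting proportion $\theta_s\in[0,1]$ of $\cN_{P(s)}$. Applying~\eqref{eq:sd} to $P(s)$, we obtain
\[
E_s(x)=(\theta_s+o(1))\,\cN_{P(s)}\big((x/s)^{1/k}\big)=\Big(\frac{k^{1-\delta}\theta_sc_{P(s)}}{s^{1/k}}+o(1)\Big)\Phi(x).
\]
Lemma~\ref{lem:sum} now shows that $D(M,N;x)/\Phi(x)$ converges to
\[
c=k^{1-\delta}\sum_{s\in\Sigma}\frac{\theta_s\,c_{P(s)}}{s^{1/k}}.
\]
This constant is positive by Theorem~\ref{thm:order}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
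Apply Theorem~\ref{thm:main} with $M$ equal to $N$ in each of its two orientations. The number of elements of $D(N)$ in $[-x,x]$ is then asymptotic to a positive multiple of $\Phi(x)$, which gives (i). A finitely generated subgroup of $\Q^\times$ contains at most $\log^{O(1)}x$ integers in $[1,x]$, which gives (ii). The locally admissible integers lie in $E^*$, so Lemma~\ref{lem:sum} bounds their number up to $x$ by $O(\Phi(x))$. This gives (iii).
\end{proof}

\section{Realizing Every Growth Rate: Proving Theorem~\ref{thm:realize}}\label{sec:realize}

We first find a Galois set with the required proportion of fixed points.

\begin{lemma}\label{lem:galois}
For every rational $\delta\in(0,1]$, there is a nonempty finite $\mathrm{Gal}(\Qbar/\Q)$-set $\Omega$ such that the elements with a fixed point on $\Omega$ have proportion $\delta$.
\end{lemma}

\begin{proof}
Every finite abelian group $B$ is a Galois group over $\Q$. If $B_1,\dots,B_r$ are subgroups, then the elements with a fixed point on $\bigsqcup_iB/B_i$ are those of $\bigcup_iB_i$. So it is enough to find a union $U$ of subgroups with $\#U=\delta\cdot\#B$.

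Write $\delta=a/b$ in lowest terms. If $a=1$, take $B=\Z/b\Z$ and $U=\{0\}$. If $1<a<b$, take $B=(\Z/2\Z)^t\times\Z/b\Z$, and put
\[
u_1:=\Big\lceil\frac{(a-1)2^t}{b-1}\Big\rceil,\qquad u_2:=a2^t-(b-1)u_1.
\]
Then $2^t-b<u_2\le2^t$, and $1\le u_1\le u_2$ when $t$ is large. Choose subsets $0\in U_1\subseteq U_2\subseteq(\Z/2\Z)^t$ of sizes $u_1$ and $u_2$. The set
\[
U:=(U_1\times\Z/b\Z)\cup(U_2\times\{0\})
\]
is a union of subgroups, and it has $(b-1)u_1+u_2=a2^t$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Take $\Omega$ as in Lemma~\ref{lem:galois}, and choose an integer $\ell>k$ such that $k\cdot\#\Omega+\ell$ is odd. Consider the graded algebra
\[
\bar A:=\Qbar[\,x_\omega\ (\omega\in\Omega),\ y\,]\big/\big(x_\omega^{k+1},\ y^{\ell+1}\big),
\]
whose generators have degree $2$. The Galois group acts semilinearly, permuting the $x_\omega$ and fixing $y$. The invariants form a simply connected Poincar\'e duality algebra $A$ over $\Q$, with $A\otimes\Qbar=\bar A$. Its formal dimension $n=2(k\cdot\#\Omega+\ell)$ is at least $6$ and is not divisible by $4$.

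In such dimensions, every simply connected rational Poincar\'e duality space is the rationalization of a smooth closed simply connected manifold (Sullivan~\cite[Theorem~13.2]{sullivan}, Barge~\cite{barge}). Let $N$ realize the formal space with cohomology $A$. By formality, every automorphism of $A$ is induced by a self-equivalence of $N_0$~\cite[Theorem~12.7]{sullivan}. Hence transposition identifies $\bG$ with the identity component of the automorphism group of $A$.

A derivation $\xi$ of $\bar A$ of degree zero satisfies $x_\omega^k\,\xi(x_\omega)=0$ and $y^\ell\,\xi(y)=0$. It must therefore send each generator to a multiple of itself. So $\bG_{\Qbar}$ is the torus that rescales the generators.

A nonnegative cocharacter is thus a tuple of nonnegative integers $\big((a_\omega)_\omega,b\big)$, and its height is $k\sum_\omega a_\omega+\ell b$. The least positive height is $k$, and $\Lambda_k\cong\Omega$ as a Galois set. The result now follows from Theorem~\ref{thm:main}.
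\end{proof}

\section{Nilpotent Groups: Proving Theorem~\ref{thm:nilpotent}}\label{sec:nilpotent}

Let $\mathfrak{n}$ be the rational Mal'cev Lie algebra of $\Gamma$. We recall the standard dictionary~\cite{gss}.
\begin{itemize}
\item The subgroups of $\Gamma$ isomorphic to $\Gamma$ are the groups $g\Gamma\subseteq\Gamma$ with $g\in\operatorname{Aut}(\mathfrak{n})$. The index of $g\Gamma$ is $|\det g|$.
\item The pro-$p$ completion $\Gamma_p$ is a compact open subgroup of $\exp(\mathfrak{n}\otimes\Q_p)$. For almost all $p$, its logarithm is the $\Z_p$-span of a fixed lattice in $\mathfrak{n}$.
\item Subgroups of finite index in $\Gamma$ correspond to families of open subgroups of the $\Gamma_p$, almost all of which are equal to $\Gamma_p$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:nilpotent}]
For finitely generated torsion-free nilpotent groups $X$ and $Y$, let $D(X,Y)$ now denote the set of finite indices of subgroups of $Y$ isomorphic to $X$. Let $\cC$ be the set of isomorphism classes of such groups with the same profinite completion as $\Gamma$. It is finite by Pickel's theorem~\cite{pickel}. We take $M=N=\Gamma$ and verify the three inputs to the proof of Theorem~\ref{thm:main}.

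\emph{Large primes.} In Section~\ref{sec:local}, take $\bA=\operatorname{Aut}(\mathfrak{n})$, $\bG=\bA^0$, $V=W=\mathfrak{n}$ and $\deg=\det$. The weights of a cocharacter sum to its height, which gives the finiteness in Lemma~\ref{lem:finite}. The second half of the proof of that lemma shows that some $\Lambda_j$ is nonempty. The definitions of $k$, $\delta$, $z$, $S$ and $P$ are unchanged. So is the proof of Proposition~\ref{prop:local}, with self-embeddings of $\Gamma$ in place of self-maps.

\emph{The analogue of Proposition~\ref{prop:return}.} For $m\in\cN_P$, let $Y\le\Gamma$ be the subgroup with $Y_p=h_p\Gamma_p$ for $p\mid m$, and $Y_p=\Gamma_p$ otherwise. It has index $m^k$ and lies in $\cC$. The stabilizer of $\Gamma_p$ in $\bA(\Q_p)$ is open. We may therefore choose $t\ge1$ with $m^t$ so close to $1$ at each $p\in S$ that $z(m^t)$ stabilizes $\Gamma_p$. By~\ref{it:z} and Proposition~\ref{prop:local}(ii), we then have $z(m^t)\Gamma_p\subseteq Y_p$ for every $p$. Hence $z(m^t)$ embeds $\Gamma$ in $Y$ with finite index.

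\emph{The analogue of Lemma~\ref{lem:factor}.} Suppose that $X\le Z$ has index $ab$, where $\gcd(a,b)=1$ and $X,Z\in\cC$. Let $Y\le Z$ be the subgroup with $Y_p=X_p$ for $p\mid b$, and $Y_p=Z_p$ otherwise. Then $Y\in\cC$, $[Z:Y]=b$ and $[Y:X]=a$.

With these inputs, the counting arguments of Sections~\ref{sec:order} and~\ref{sec:constant} apply without change.
\end{proof}

\end{document}
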